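\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[]{The First Betti Number of Thick Negatively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold of dimension $n\geq 3$, with sectional curvature in $[-b^2,-1]$ and injectivity radius at least $R\geq 1$. We show that $b_1(M)\leq C\vol(M)/R^{c}$, where $C,c>0$ depend only on $n$ and $b$. The pinching constant $b$ is arbitrary. This proves a uniform and quantitative form of the Dodziuk--Singer conjecture in degree one.

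The corresponding pointwise bound for harmonic forms is false. We prove it on average, by applying mass transport to level sets in the sphere at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian $n$-manifold whose sectional curvature satisfies
\begin{equation}\label{eq:pinch}
-b^2\leq K\leq -1 .
\end{equation}
We write $\inj(M)$ for its injectivity radius, and $M_{<R}$ for the set of points where the injectivity radius is less than $R$. Betti numbers are taken with real coefficients.

When $\inj(M)\geq1$, the Betti numbers of $M$ are at most a constant times its volume. One would like to know whether they must be much smaller than the volume once $\inj(M)$ is large. In the middle degree they need not be, as hyperbolic surfaces show. In other degrees, the question is a uniform version of the conjecture of Dodziuk and Singer~\cite{Dodziuk}, which predicts that the $L^2$-Betti numbers of $M$ vanish outside the middle degree.

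For locally symmetric spaces the question goes back to DeGeorge and Wallach~\cite{DW}; see also Xue~\cite{Xue}. In variable curvature, Donnelly and Xavier~\cite{DX} proved $L^2$-vanishing when $b$ is small compared to $n$. Di Cerbo and Stern~\cite{DCS} bounded Betti numbers in terms of volume and injectivity radius, assuming that the sectional curvature is sufficiently pinched or that the Ricci curvature is sufficiently negative. These arguments estimate harmonic forms on one ball at a time, and no such argument can work for all $b$. Indeed, for $b>n-2$, Anderson~\cite{Anderson} constructed complete simply connected manifolds that satisfy \eqref{eq:pinch} and carry nonzero $L^2$ harmonic $1$-forms.

Without a pinching hypothesis, the $L^2$-Betti numbers are known to vanish outside the middle degree in dimension three, by Lott and L\"uck~\cite{LL} and geometrization, and in dimension four, by a recent preprint of OpenAI~\cite{OpenAI} that treats all aspherical manifolds. Through L\"uck's theorem~\cite{Luck}, these statements control towers of covers of one fixed manifold. They do not give a bound that is uniform in $M$.

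We answer the question in degree one, in all dimensions and for all $b$.

\begin{theorem}\label{thm:main}
Let $n\geq3$, $b\geq1$ and $0<r_0\leq1$. There are $C,c>0$ such that every closed $n$-manifold $M$ with $-b^2\leq K\leq-1$ and $\inj(M)\geq r_0$ satisfies
$$b_1(M)\leq C\left(\frac{\vol(M)}{R^{c}}+\vol(M_{<R})\right)\qquad\text{for all } R\geq1.$$
In particular, $b_1(M)\leq C\vol(M)/\inj(M)^c$ whenever $\inj(M)\geq 1$.
\end{theorem}

Ab\'ert, Bergeron, Biringer and Gelander~\cite{ABBG} showed that, in pinched negative curvature and dimension other than three, normalized Betti numbers converge along Benjamini--Schramm convergent sequences. Theorem~\ref{thm:main} evaluates the limit in degree one, for uniformly discrete sequences with a simply connected limit. The manifolds need not cover a common manifold.

\begin{corollary}\label{cor:bs}
Let $M_i$ be closed $n$-manifolds, $n\geq3$, that satisfy \eqref{eq:pinch} and have $\inf_i\inj(M_i)>0$. If $\vol((M_i)_{<R})/\vol(M_i)\to0$ for every $R$, then $b_1(M_i)/\vol(M_i)\to0$.
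\end{corollary}

\noindent The same estimate applies to forms on the universal cover, and in dimension four it controls all the Betti numbers.

\begin{corollary}\label{cor:ltwo}
Let $M$ be a closed negatively curved $n$-manifold, $n\geq3$.
\begin{enumerate}
\item We have $b_1^{(2)}(\widetilde M)=b_{n-1}^{(2)}(\widetilde M)=0$.
\item If $n=4$, $M$ is orientable, \eqref{eq:pinch} holds and $\inj(M)\geq1$, then $|b_2(M)-\chi(M)|\leq C\vol(M)/\inj(M)^c$, where $C,c>0$ depend only on $b$.
\end{enumerate}
\end{corollary}

Here is the idea of the proof. If $b_1(M)$ is large, then around many points of the universal cover there is a harmonic function with small energy on a large ball. Each such function gives a one-parameter family of connected hypersurfaces in the sphere at infinity, which we call walls. Since the energy is small, walls from different families rarely meet. A family of walls has to branch at many places. On the other hand, walls that branch at the same place are nested, which forces one of them to pass near the centers of all the other families, at a cost in energy. Mass transport compares these two counts.

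Several ingredients are adapted from earlier work. Finite energy functions on the boundary of a hyperbolic space, and the use of their connected level sets, come from Pansu~\cite{Pansu}, Bourdon--Pajot~\cite{BP} and Bourdon--Kleiner~\cite{BK}. The bound on branching is modeled on Kneser's finiteness argument, as used by Dunwoody~\cite{Dunwoody} for tracks. The mass transport principle is that of H\"aggstr\"om~\cite{Haggstrom} and Benjamini, Lyons, Peres and Schramm~\cite{BLPS}.

We obtain nothing in degrees $2\leq k\leq n-2$ beyond Corollary~\ref{cor:ltwo}, and we make no attempt to optimize $c$. It would be interesting to know whether Corollary~\ref{cor:bs} remains true when \eqref{eq:pinch} is replaced by $|K|\leq1$.

\section{Shadows, walls and an oscillation estimate}\label{sec:walls}

From now on $M$ is as in Theorem~\ref{thm:main}, $X$ is its universal cover, and $\Gamma$ is the deck group. The letters $C,c$ stand for positive constants that depend only on $n,b,r_0$, and that may change from one occurrence to the next.

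Let $V\subset X$ be the preimage of a maximal $r_0$-separated subset of $M$. Then $\Gamma$ acts freely on $V$, every point of $X$ is within distance $1$ of $V$, and
\begin{equation}\label{eq:net}
|V\cap B(y,r)|\leq Ce^{Cr},\qquad |V/\Gamma|\leq C\vol(M).
\end{equation}
We call the elements of $V$ \emph{vertices}.

For a harmonic function $u$, the Bochner formula with the mean value inequality, and the Cheng--Yau gradient estimate, give
\begin{equation}\label{eq:elliptic}
|du(y)|^2\leq C\int_{B(y,r_0)}|du|^2,\qquad
\sup_{B(y,1)}|du|\leq C\operatorname*{osc}_{B(y,2)}u .
\end{equation}
For $x\in V$ and $R\geq2$, set
$$\kappa_R(x)=\sup\Big\{\sup_{B(x,1)}|du|^2\ :\ u\text{ harmonic on }B(x,R),\ \int_{B(x,R)}|du|^2\leq1\Big\}.$$
This function is $\Gamma$-invariant, and $\kappa_R\leq C$ by \eqref{eq:elliptic}.

Let $S$ be the sphere at infinity of $X$. Each $x\in X$ gives two metrics on $S$: the angle $\angle_x$, which makes $S$ a round $(n-1)$-sphere, and the visual metric $d_x(\xi,\eta)=e^{-(\xi|\eta)_x}$ of Bourdon~\cite{Bourdon}. We write $\gamma^x_\xi$ for the unit speed ray from $x$ to $\xi$. The \emph{shadow} of $z$ seen from $x$ is
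$$O_x(z)=\{\xi\in S:\gamma^x_\xi\text{ meets the closed ball }B(z,4)\}.$$
It is connected, being either $S$ or the radial projection of a ball. We will use the following standard comparison facts; see \cite{Bourdon} and \cite[III.H]{BH}.
\begin{enumerate}
\item[(G1)] Geodesic triangles, possibly with an ideal vertex, are $1$-slim. If $\angle_z(x,\xi)\geq\pi/2$, then $\gamma^x_\xi$ passes within distance $1$ of $z$.
\item[(G2)] $c\,d_x^{\,b}\leq\angle_x\leq\pi d_x$, and $d_x\geq e^{-d(x,z)}d_z$.
\item[(G3)] The $d_x$-diameter of $O_x(z)$ is at most $Ce^{-d(x,z)}$. If $d_x(\xi,\eta)\leq e^{-t}$, then $d(\gamma^x_\xi(t),\gamma^x_\eta(t))\leq C$.
\item[(G4)] For any $\xi,\xi'\in S$, one of the rays $\gamma^x_\xi,\gamma^x_{\xi'}$ passes within distance $(\xi|\xi')_y+C$ of $y$.
\end{enumerate}
When $x$ is understood we drop it from the notation, and write $|z|=d(x,z)$.

A \emph{wall} is a continuum $E\subset S$ whose complement has exactly two components, each with boundary $E$. These components are the \emph{sides} of $E$.

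\begin{definition}\label{def:family}
An \emph{$(\Omega,R)$-family} at $x\in V$ consists of two continua $A,B\subset S$ and, for almost every $t\in(0,1)$, a wall $E_t$ with a chosen side $H_t$, subject to the following conditions.
\begin{enumerate}
\item[(W1)] Both $A$ and $B$ have $\angle_x$-diameter at least $1/\Omega$.
\item[(W2)] We have $A\subset H_t$ and $B\cap H_t=\emptyset$, and $H_{t'}\subset H_t$ for $t<t'$.
\item[(W3)] If $T(z)$ is the smallest closed interval that contains every $t$ for which $E_t$ meets $O(z)$, then
$$\sum_{z\in V,\ |z|\leq R/2}|T(z)|^2\leq\Omega .$$
\end{enumerate}
\end{definition}

The main result of this section produces such families from harmonic functions.

\begin{proposition}\label{prop:walls}
There is a constant $C$ such that if $Q\geq C$, $R\geq C\log Q$ and $\kappa_R(x)>1/Q$, then there is a $(Q^C,R)$-family at $x$.
\end{proposition}

Fix a harmonic function $u$ on $B(x,R)$ with energy at most $1$ and with $\sup_{B(x,1)}|du|^2>1/Q$. Define
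$$\varphi:S\longrightarrow\mathbb R,\qquad \varphi(\xi)=u(\gamma_\xi(R/2)).$$
We first show that a large continuum always contains a point where $\varphi$ is close to the values of $u$ above it.

\begin{lemma}\label{lem:vertical}
There are numbers $\eps(z)\geq\sup_{B(z,1)}|du|$, for $z\in V$ with $|z|\leq R/2$, such that $\sum_z\eps(z)^2\leq C$ and the following holds. If a continuum $E\subset S$ meets $O(z)$ and has $d_x$-diameter at least $e^{-|z|}/2$, then $|\varphi(\eta)-u(z)|\leq\eps(z)$ for some $\eta\in E$.
\end{lemma}

\begin{proof}
Pick $\xi\in E\cap O(z)$. Lemma~\ref{lem:measure} gives a probability measure $\mu$ on $E$, supported within $d_x$-distance $e^{-|z|}/4$ of $\xi$, with $\mu(Z)\leq4e^{|z|}\diam Z$ for all $Z$. By (G3), there is a constant $C_1\geq2$ such that
\begin{equation}\label{eq:below}
d(\gamma_\eta(|z|),z)\leq C_1
\end{equation}
for all $\eta$ in the support of $\mu$. Set $a(w)=\sup_{B(w,C_1)}|du|$. By \eqref{eq:net} and \eqref{eq:elliptic}, the sum of $a(w)^2$ over the vertices with $|w|\leq R/2+1$ is at most $C$.

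For an integer $0\leq j\leq R/2-|z|$, let $w_j(\eta)$ be a measurably chosen vertex within distance $1$ of $\gamma_\eta(|z|+j)$. Integrating $du$ from $z$ to $\gamma_\eta(|z|)$, and then along the ray, gives
$$|\varphi(\eta)-u(z)|\leq C_1a(z)+\sum_j a(w_j(\eta)).$$
Let $W_j(z)$ be the set of vertices within distance $1$ of $\gamma_\eta(|z|+j)$ for some $\eta\in S$ satisfying \eqref{eq:below}. By (G3), the event $w_j(\eta)=w$ has diameter at most $Ce^{-|z|-j}$, and hence measure at most $Ce^{-j}$. So by the Cauchy--Schwarz inequality,
$$\int|\varphi-u(z)|\,d\mu\leq C_1a(z)+C\sum_je^{-j/2}\Big(\sum_{w\in W_j(z)}a(w)^2\Big)^{1/2}.$$
The right side does not depend on $E$, and we take it as $\eps(z)$. If $w\in W_j(z)$, then $|z|$ is within $1$ of $|w|-j$, and $z$ is within distance $C$ of the segment $[x,w]$. Thus, for each $j$, a vertex $w$ lies in $W_j(z)$ for at most $C$ vertices $z$. Minkowski's inequality now gives $\sum_z\eps(z)^2\leq C$.
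\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:walls}]
By \eqref{eq:elliptic}, we may add a constant to $u$ so that it takes both values $\pm4\delta$ on $B(x,2)$, where $\delta=cQ^{-1/2}$. Also $|du|\leq C$ on $B(x,R-1)$.

We begin by finding $A$ and $B$. Let $v=\max(u-3\delta,0)$ and $m(r)=\int_{B(x,r)}v^2$. Since $u$ is Lipschitz, $m(3)\geq c\delta^{n+2}$. Let $\chi$ be a cutoff function that equals $1$ on $B(x,r)$, vanishes outside $B(x,r+2)$, and has $|d\chi|\leq1/2$. The bottom of the spectrum of $X$ is at least $(n-1)^2/4\geq1$, by McKean's inequality~\cite{McKean}. As $u$ is harmonic,
$$m(r)\leq\int|d(\chi v)|^2=\int|d\chi|^2v^2\leq\tfrac14\,m(r+2).$$
Hence $m(r)\geq c\,2^r\delta^{n+2}$ for $3\leq r\leq R/2$. Since $v\leq Cr$ on $B(x,r)$, at least $c\,2^r\delta^{n+2}/r^2$ vertices of $B(x,r+1)$ lie within distance $1$ of $\{u>3\delta\}$. At most $C/\delta^2$ vertices have $\eps(z)>\delta/2$. So there is a vertex $z$ with
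$$|z|\leq C\log Q,\qquad\eps(z)\leq\delta/2,\qquad u(z)\geq5\delta/2 .$$

By (G1), the shadow $O(z)$ contains a hemisphere of the round metric $\angle_z$. As $n\geq3$, it contains a two-dimensional hemisphere, which we regard as a square whose sides are four equal arcs. By (G2), a continuum joining opposite sides has $d_x$-diameter at least $e^{-|z|}/2$. Lemma~\ref{lem:vertical} shows that no such continuum lies in $\{\varphi\leq\delta\}$. By Lemma~\ref{lem:hex}, there is one in $\{\varphi\geq\delta\}$, and we call it $A$. The same argument applied to $-u$ gives $B\subset\{\varphi\leq-\delta\}$. By (G2), both have $\angle_x$-diameter at least some $\alpha\geq Q^{-C}$, which is (W1).

Next we construct the walls. The function $\psi=(\varphi+\delta)/2\delta$ is smooth on the unit sphere at $x$, with $\psi\geq1$ on $A$ and $\psi\leq0$ on $B$. Let $t\in(0,1)$ be a regular value, and let $U_t$ be the component of $\{\psi>t\}$ that contains $A$. Each component of $\partial U_t$ is a connected closed hypersurface in a sphere of dimension at least two, and so is a wall. Exactly one of them separates $A$ from $B$. Call it $E_t$, and let $H_t$ be its side containing $A$. If $t<t'$, then $E_{t'}\subset U_t\subset H_t$. The connected set $S\setminus H_t$ then misses $E_{t'}$ and contains $B$, so it misses $H_{t'}$. This proves (W2).

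It remains to check (W3). The complement of a round cap is connected, so a cap that contains $E_t$ must contain $A$ or $B$. Therefore $E_t$ has $\angle_x$-diameter at least $\alpha/2$, and $d_x$-diameter at least $\alpha/2\pi$. So Lemma~\ref{lem:vertical} applies to every $E_t$ that meets $O(z)$, as soon as $|z|\geq C\log Q$. Since $\psi=t$ on $E_t$, we get $|T(z)|\leq\eps(z)/\delta$ for these $z$. There are at most $Q^C$ other vertices, and each has $|T(z)|\leq1$. Summing gives (W3).
\end{proof}

To each family we associate the function
$$f(\xi)=\big|\{t\in(0,1):\xi\in H_t\}\big|.$$
Thus $f=1$ on $A$ and $f=0$ on $B$. A point $\xi$ lies in $H_t$ if $t<f(\xi)$, and does not if $t>f(\xi)$. Since shadows are connected,
\begin{equation}\label{eq:osc}
|f(\xi)-f(\eta)|\leq|T(z)|\qquad\text{for all }\xi,\eta\in O(z).
\end{equation}

Finally, we show that the walls of two nearby families rarely meet. Here and below, a superscript or subscript records the base vertex of a family.

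\begin{lemma}\label{lem:disjoint}
Suppose that $R\geq C$, and that we are given $(\Omega,R)$-families at $x$ and $y$, where $d(x,y)\leq R/8$. Then the pairs $(s,t)$ with $E^x_s\cap E^y_t\neq\emptyset$ lie in a set of area at most $C\Omega/R$.
\end{lemma}

\begin{proof}
Let $\xi\in E^x_s\cap E^y_t$. For $R/8+2\leq r\leq R/4$, the point $\gamma^x_\xi(r)$ is within distance $1$ of $\gamma^y_\xi$, by (G1). So there are at least $cR$ vertices $z\in B(x,R/2)\cap B(y,R/2)$ with $\xi\in O_x(z)\cap O_y(z)$, and for each of them $(s,t)\in T_x(z)\times T_y(z)$. By (W3) and the Cauchy--Schwarz inequality, the rectangles $T_x(z)\times T_y(z)$ have total area at most $\Omega$.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

We will prove the following stronger statement, which says that $\kappa_R$ is small on average.

\begin{theorem}\label{thm:stronger}
For all $R\geq2$,
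$$\sum_{x\in V/\Gamma}\kappa_R(x)\leq CR^{-c}\,|V/\Gamma|.$$
\end{theorem}

Let us first deduce Theorem~\ref{thm:main}. Choose an orthonormal basis $\alpha_i$ of the harmonic $1$-forms on $M$, so that $b_1(M)=\int_M\sum_i|\alpha_i|^2$. Evaluation at a point $y$ is a linear map of rank at most $n$, and hence
\begin{equation}\label{eq:rank}
\sum_i|\alpha_i(y)|^2\leq n\sup\{|\alpha(y)|^2:\alpha\text{ harmonic},\ \|\alpha\|_2=1\}.
\end{equation}
By \eqref{eq:elliptic} this is at most $C$ everywhere, so we may assume that $R\geq3$. If $y\notin M_{<R}$ and $x$ is a vertex within distance $1$ of a lift of $y$, then $B(x,R-1)$ embeds in $M$. On this ball $\alpha$ is the differential of a harmonic function, so \eqref{eq:rank} is at most $n\kappa_{R-1}(x)$. Therefore
$$b_1(M)\leq C\sum_{x\in V/\Gamma}\kappa_{R-1}(x)+C\vol(M_{<R}),$$
and Theorem~\ref{thm:main} follows from Theorem~\ref{thm:stronger} and \eqref{eq:net}.

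\vspace{2mm}

To prove Theorem~\ref{thm:stronger}, we need a way to say where a family branches that does not refer to its base vertex. Choose a geodesic line through each vertex, $\Gamma$-equivariantly, and call its two endpoints the \emph{markers} of that vertex. We regard a marker as labeled by its vertex. A \emph{triple} is an ordered triple $(\beta_1,\beta_2,\beta_3)$ of markers whose vertices are pairwise within distance $3$. The group $\Gamma$ acts freely on the set $\mathcal T$ of triples, and
$$|\mathcal T/\Gamma|\leq C|V/\Gamma|.$$

Let $P$ be a multiple of $50$, and put $\delta=1/(5\Omega P^3)$. A \emph{grid interval} is an interval $[j/P,(j+1)/P]\subset[0,1]$. Given an $(\Omega,R)$-family at $x$, call a grid interval $J$ \emph{light} if
$$N_x(J):=\#\{z\in V:|z|\leq R/2,\ J\subset T(z)\}\leq100\,\Omega P.$$

\begin{definition}\label{def:split}
The vertex $x$ \emph{splits} the triple $(\beta_1,\beta_2,\beta_3)$ if
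\begin{enumerate}
\item the vertices of the triple lie in $B(x,5\Omega P^2)$;
\item $f(\beta_1)+\delta\leq f(\beta_2)\leq f(\beta_3)-\delta$;
\item one of the intervals $[f(\beta_1),f(\beta_2)]$ and $[f(\beta_2),f(\beta_3)]$ contains three consecutive grid intervals, of which the middle one is light.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:counts}
There are constants $C,c>0$ with the following property. Suppose that $\Omega\geq C$, $P\geq\Omega^C$ and $R\geq P^{14}$, and that an $(\Omega,R)$-family is given at each vertex of a set $V'\subset V$. Then
\begin{enumerate}
\item every $x\in V'$ splits at least $\Omega^{-1}P^{1+c}$ triples;
\item every triple is split by at most $\Omega^CP$ vertices of $V'$.
\end{enumerate}
\end{proposition}

We postpone the proof, and explain how the proposition gives Theorem~\ref{thm:stronger}. Let $Q$ be large, let $V'=\{x\in V:\kappa_R(x)>1/Q\}$, and let $\Omega=Q^C$ be as in Proposition~\ref{prop:walls}. Take $P$ to be a large fixed power of $Q$, rounded to a multiple of $50$, and assume that $R\geq P^{14}$. Choose a family at one vertex in each $\Gamma$-orbit of $V'$, and translate it to the others.

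Now let each $x\in V'$ send unit mass to every triple that it splits. This rule is $\Gamma$-invariant, so the mass transport principle applies:
\begin{equation}\label{eq:mtp}
\sum_{x\in V'/\Gamma}\#\{\tau:x\text{ splits }\tau\}=\sum_{\tau\in\mathcal T/\Gamma}\#\{x:x\text{ splits }\tau\}.
\end{equation}
Indeed, both sides count the $\Gamma$-orbits of pairs $(x,\tau)$ in which $x$ splits $\tau$. By Proposition~\ref{prop:counts},
$$|V'/\Gamma|\,\Omega^{-1}P^{1+c}\leq C\,|V/\Gamma|\,\Omega^CP .$$
If the power defining $P$ is large enough, this gives $|V'/\Gamma|\leq|V/\Gamma|/Q$. As $\kappa_R\leq C$, we conclude that $\sum_{V/\Gamma}\kappa_R\leq C|V/\Gamma|/Q$ whenever $R\geq Q^C$. Taking $Q=R^c$ proves Theorem~\ref{thm:stronger} for large $R$, and for bounded $R$ it is trivial.

\begin{proof}[Proof of Proposition~\ref{prop:counts}(1)]
All vertices in this proof have $|z|\leq R/2$. Call $z$ \emph{steep} if $|T(z)|\geq1/P$. By (W3) there are at most $\Omega P^2$ steep vertices. So there is an integer $1\leq D\leq4\Omega P^2$ such that no vertex with $\big||z|-D\big|\leq1$ is steep. Also,
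$$\sum_JN_x(J)\leq\sum_{z\text{ steep}}P\,|T(z)|\leq\Omega P^2,$$
so at most $P/100$ grid intervals are not light.

Let $k=c\log P$, with $c$ small. Call $z$ \emph{exceptional} if $|z|\leq k$ or $|T(z)|\geq1/10$. By \eqref{eq:net} and (W3), there are at most $Ce^{Ck}+100\Omega\leq P/400$ exceptional vertices.

Divide $[1/5,4/5]$ into $3P/50$ \emph{blocks}, each made of ten consecutive grid intervals. A block is \emph{good} if its ten intervals are light, and it does not contain $f(\beta)$ for any marker $\beta$ of an exceptional vertex. At least $P/25$ blocks are good.

The values of $f$ at the markers of steep vertices form a set of size at most $2\Omega P^2$, whose $\delta$-neighborhood has measure less than $1/P$. So in each good block we can choose $p$ interior to the first grid interval and $q$ interior to the last, both outside this neighborhood.

We claim that for every good block and every path $\sigma:[0,1]\to S$ from $B$ to $A$, there is a triple $(\beta_1,\beta_2,\beta_3)$ that $x$ splits, such that
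\begin{equation}\label{eq:claim}
f(\beta_2)\in[p,q],\qquad |z_2|>k,\qquad \sigma\text{ meets }O(z_2),
\end{equation}
where $z_2$ is the vertex of $\beta_2$.

To see this, consider the map
$$\Phi:[0,1]\times[0,D]\longrightarrow X,\qquad\Phi(s,r)=\gamma_{\sigma(s)}(r).$$
Triangulate the rectangle so that every triangle has image of diameter at most $1$. For each node $v=(s,r)$ of the triangulation, choose a vertex $z(v)$ within distance $1$ of $\Phi(v)$. Then $\sigma(s)\in O(z(v))$. By (G1), one of the two markers of $z(v)$, say $\beta(v)$, is the endpoint of a ray from $x$ that passes within distance $1$ of $z(v)$. If $v$ and $v'$ belong to a common triangle, then $d(z(v),z(v'))\leq3$, and so $\beta(v')\in O(z(v))$. By \eqref{eq:osc},
\begin{equation}\label{eq:adjacent}
|f(\beta(v))-f(\beta(v'))|\leq|T(z(v))|,\qquad|f(\beta(v))-f(\sigma(s))|\leq|T(z(v))| .
\end{equation}
Color $v$ \emph{low}, \emph{middle} or \emph{high} according as $f(\beta(v))$ is less than $p$, in $[p,q]$, or greater than $q$. If $z(v)$ is exceptional, then $v$ is not middle, because the block is good.

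On the side $r=0$, every $z(v)$ is exceptional. On the side $s=0$ we have $f(\sigma(0))=0$, so by \eqref{eq:adjacent} either $z(v)$ is exceptional or $v$ is low. Likewise, on the side $s=1$ either $z(v)$ is exceptional or $v$ is high. So these three sides have no middle node. On the side $r=D$, no $z(v)$ is steep. Hence its left corner is low, its right corner is high, and none of its edges joins a low node to a high one.

It follows that an odd number of boundary edges join a low node to a high node. As in Sperner's lemma, some triangle then has all three colors. Let $\beta_1,\beta_2,\beta_3$ be the markers of its low, middle and high nodes. They form a triple in $B(x,D+1)$ that satisfies \eqref{eq:claim}. By \eqref{eq:adjacent} all three vertices are steep, so the choice of $p$ and $q$ gives condition (2) of Definition~\ref{def:split}. Condition (3) holds because $[f(\beta_1),f(\beta_3)]$ contains the eight inner intervals of the block, all of which are light. This proves the claim.

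Different good blocks give different triples. So for every path $\sigma$, there are at least $P/25$ triples that $x$ splits, with $|z_2|>k$ and with $\sigma$ meeting $O(z_2)$. Now take $\sigma$ to be the random path of Lemma~\ref{lem:path}. If $|z_2|>k$, then $O(z_2)$ has $\angle_x$-diameter at most $Ce^{-k}$, so $\sigma$ meets it with probability at most $C(\Omega e^{-k})^{1/2}$. Taking expectations, $x$ splits at least $cP(e^k/\Omega)^{1/2}$ triples. Since $k=c\log P$, part (1) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:counts}(2)]
Fix a triple $(\beta_1,\beta_2,\beta_3)$. We count the vertices $y$ that split it and for which the three grid intervals
$$J_y^-<J_y<J_y^+$$
of Definition~\ref{def:split} lie in $[f_y(\beta_2),f_y(\beta_3)]$. The other case is symmetric: one exchanges $\beta_1$ with $\beta_3$ and $A$ with $B$, and replaces each $H_t$ by its complement. Let $Y$ be a set of $m\leq P^2$ such vertices. We will show that $m\leq\Omega^CP$. As $P$ exceeds a large power of $\Omega$, this bound is less than $P^2$, and so it holds for the set of all such vertices.

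For each $y\in Y$, choose independent uniform levels
$$s_y\in[f_y(\beta_1),f_y(\beta_2)],\qquad t_y^-\in J_y^-,\qquad t_y^+\in J_y^+ .$$
Their densities are at most $1/\delta$, and the vertices in $Y$ are pairwise within distance $10\Omega P^2\leq R/8$. By Lemma~\ref{lem:disjoint}, the probability that two of the corresponding walls, from different families, intersect is at most
$$9m^2\delta^{-2}\cdot C\Omega/R\leq CP^{13}/R<1 .$$
So we can fix generic levels for which this does not happen. Write
$$K_y=H^y_{s_y},\qquad G_y^-=H^y_{t_y^-},\qquad G_y^+=H^y_{t_y^+}.$$
All of these sets contain $\beta_3$ and miss $\beta_1$. By Lemma~\ref{lem:nested} and (W2), they are totally ordered by inclusion. Moreover, $\beta_2$ lies in every $K_y$ and in no $G^\pm_y$.

Choose $x\in Y$ for which $G_x^+$ is largest. Then for every $y\in Y$,
\begin{equation}\label{eq:sandwich}
A_y\subset G_y^+\subset G_x^+\subset G_x^-\subset K_y\subset S\setminus B_y .
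\end{equation}
So the two walls $E^x_{t_x^\pm}$ meet every connected set that meets both $A_y$ and $B_y$.

We now find a shadow with this property. By (W1) and (G2), each of $A_y$ and $B_y$ contains two points with $(\xi|\xi')_y\leq\log(\pi\Omega)$. By (G4), each therefore contains the endpoint of a ray from $x$ that passes within distance $h=\log\Omega+C$ of $y$. If $d(x,y)\leq h+2$, let $z_y=x$. Otherwise, let $z_y$ be a vertex within distance $1$ of the point of $[x,y]$ at distance $h+2$ from $y$. By (G1), both rays pass within distance $2$ of $z_y$. So $O_x(z_y)$ meets both $A_y$ and $B_y$.

By \eqref{eq:sandwich}, the interval $T_x(z_y)$ contains $t_x^-$ and $t_x^+$, and hence contains $J_x$. We have $d(x,z_y)\leq R/2$ and $d(y,z_y)\leq h+3$. By \eqref{eq:net}, the map $y\mapsto z_y$ is at most $\Omega^C$-to-one. Since $J_x$ is light,
$$m\leq\Omega^CN_x(J_x)\leq100\,\Omega^{C+1}P .\qedhere$$
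\end{proof}

\begin{remark}
The group enters the proof of Theorem~\ref{thm:stronger} only through \eqref{eq:mtp}, and some such input is needed: in Anderson's examples there are points where $\kappa_R$ does not tend to zero. Also, for $n=3$ the decay in Theorem~\ref{thm:stronger} cannot be faster than polynomial. In hyperbolic $3$-space, the harmonic extension of a linear function on the sphere has energy at most $CR$ on $B(x,R)$, so $\kappa_R\geq c/R$.
\end{remark}

\section{$L^2$-Betti numbers and dimension four}

Corollary~\ref{cor:bs} follows from Theorem~\ref{thm:main} by letting first $i$ and then $R$ tend to infinity. We turn to the other application.

\begin{named}{Corollary~\ref{cor:ltwo}}
Let $M$ be a closed negatively curved $n$-manifold, $n\geq3$.
\begin{enumerate}
\item We have $b_1^{(2)}(\widetilde M)=b_{n-1}^{(2)}(\widetilde M)=0$.
\item If $n=4$, $M$ is orientable, \eqref{eq:pinch} holds and $\inj(M)\geq1$, then $|b_2(M)-\chi(M)|\leq C\vol(M)/\inj(M)^c$, where $C,c>0$ depend only on $b$.
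\end{enumerate}
\end{named}

\begin{proof}
After rescaling, $M$ satisfies the hypotheses of Theorem~\ref{thm:main} for some $b$ and $r_0$. Let $\alpha_i$ be an orthonormal basis of the $L^2$ harmonic $1$-forms on $X$. Then $b_1^{(2)}(X)$ is the integral of $\sum_i|\alpha_i|^2$ over a fundamental domain. Every $L^2$ harmonic form on $X$ is closed and coclosed, and so is the differential of a harmonic function. Arguing as in \eqref{eq:rank}, we get
$$b_1^{(2)}(X)\leq C\sum_{x\in V/\Gamma}\kappa_R(x)$$
for every $R$. By Theorem~\ref{thm:stronger}, the right side tends to zero. The Hodge star gives the statement in degree $n-1$.

For (2), Poincar\'e duality gives $b_2(M)-\chi(M)=2b_1(M)-2$. Now apply Theorem~\ref{thm:main}, and absorb the constant term using $\vol(M)\geq c\inj(M)^4$.
\end{proof}

\appendix

\section{Some notes on continua in spheres}

We collect here the elementary facts used above.

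\begin{lemma}\label{lem:measure}
Let $E$ be a metric continuum of diameter at least $2r$, and let $\xi\in E$. There is a Borel probability measure $\mu$ on $E$, supported within distance $r$ of $\xi$, such that $\mu(Z)\leq\diam(Z)/r$ for every Borel set $Z$.
\end{lemma}

\begin{proof}
The $1$-Lipschitz function $d(\xi,\cdot)$ takes every value in $[0,r]$ on $E$. As $E$ is compact, it has a Borel section over $[0,r]$. Push normalized Lebesgue measure forward by this section.
\end{proof}

\begin{lemma}\label{lem:hex}
If a square is the union of two closed sets, then one of them contains a continuum that joins two opposite sides.
\end{lemma}

\begin{proof}
Tile the square by a fine hexagonal board, and color each cell by one of the two sets that it meets. By the Hex theorem~\cite{Gale}, a monochromatic chain of cells joins two opposite sides. Let the mesh tend to zero, and take a Hausdorff limit along a subsequence in which the color and the sides are fixed.
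\end{proof}

\begin{lemma}\label{lem:nested}
Let $H$ and $H'$ be sides of disjoint walls. If some point lies in both and some point lies in neither, then $H\subset H'$ or $H'\subset H$.
\end{lemma}

\begin{proof}
The wall $\partial H'$ is connected, so it lies in one side of $\partial H$. The closure of the other side is connected and misses $\partial H'$. Hence one of $H$ and $S\setminus H$ is contained in one of $H'$ and $S\setminus H'$. The hypotheses rule out $H\subset S\setminus H'$ and $S\setminus H\subset H'$.
\end{proof}

\begin{lemma}\label{lem:path}
Let $A$ and $B$ be continua of diameter at least $1/\Omega$ in the round sphere $S^{n-1}$, where $n\geq3$ and $\Omega\geq 1$. There is a random path from $B$ to $A$ that meets any given ball of radius $r$ with probability at most $C(\Omega r)^{1/2}$.
\end{lemma}

\begin{proof}
We may assume that $\Omega r\leq1/4$. By Lemma~\ref{lem:measure}, there are random points $\xi\in A$ and $\eta\in B$, each of which lies in any given ball of radius $s$ with probability at most $4\Omega s$. Let $\zeta$ be an independent uniform point of the sphere, and join $\eta$ to $\zeta$ and $\zeta$ to $\xi$ by shortest arcs. By symmetry it is enough to consider the second arc.

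Let $p$ be the center of the given ball, and put $s=(r/\Omega)^{1/2}\geq2r$. The point $\xi$ is within distance $s$ of $p$ or $-p$ with probability at most $8\Omega s$. Otherwise, the arc can meet the ball only if its direction at $\xi$ lies in a cap of radius $Cr/s$. This direction is uniform in a sphere of dimension $n-2\geq1$, so this has probability at most $Cr/s$. Both terms are at most $C(\Omega r)^{1/2}$.
\end{proof}

\end{document}
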